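\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
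\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Tbar}{\overline{T}}
\newcommand{\Sbar}{\overline{S}}

\title[Weil bounds for Bessel functions]{On Bessel sheaves and Weil bounds for generic representations of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Weil bound for all values of the Bessel function of every irreducible generic representation of a connected reductive group over a finite field $\F_q$. On the Bruhat cell attached to a parabolic subgroup $P$, the normalized Bessel function is the trace function of a lisse sheaf that is pure of weight zero and has rank $[W:W_P]$. The resulting bound $[W:W_P]\,q^{-\dim(G/P)/2}$ is optimal, and it holds for every $q$. For the open cell of $\GL_n$ and representations in general position, we also show that the monodromy group contains $\SL_{n!}$ when the characteristic exceeds $\max(n,5)$, and we deduce a Sato--Tate law.
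\end{abstract}

\maketitle

\section{Introduction}

An irreducible generic representation of a finite reductive group has a distinguished matrix coefficient, its \emph{Bessel function}. It is the basic computational object attached to the representation. Here are some of its uses for general linear groups.
\begin{itemize}
\item Tensor product gamma factors are sums of products of Bessel functions, and this leads to the converse theorem \cite{Nien}.
\item A cuspidal representation can be written down in matrix form from its Bessel function \cite{AJ}.
\item Identities between Bessel functions of Speh representations yield identities between matrix Kloosterman sums \cite{CZ}.
\end{itemize}
For $\GL_2$ the Bessel function on the open cell is a Kloosterman sum, and its size is governed by Weil's bound. In this paper we prove the corresponding statement for all groups, all generic representations and all group elements.

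Let $\F$ be a field with $q$ elements and characteristic $p$, let $\F_m$ be its extension of degree $m$, and let $\psi\colon\F\to\mathbb{C}^\times$ be a non-trivial character. Let $G$ be a connected reductive group over $\F$ with a Borel subgroup $B=TU$ defined over $\F$. Let $W$ be the absolute Weyl group and $\Delta$ the set of simple roots. Fix a homomorphism $\phi\colon U\to\Ga$ over $\F$ that is \emph{non-degenerate}: it is an isomorphism on each simple root subgroup and is trivial on the other root subgroups. An irreducible representation $\pi$ of $G(\F)$ is \emph{generic} if its restriction to $U(\F)$ contains $\psi\circ\phi$. Its Bessel function is
$$\cJ_\pi(g)=\frac{1}{|U(\F)|}\sum_{u\in U(\F)}\psi(-\phi(u))\tr\pi(gu).$$

For $I\subset\Delta$, let $L_I$ be the standard Levi subgroup, $W_I$ its Weyl group and $w_I\in W_I$ the longest element. Write $w_0=w_\Delta$ and $d_I=\ell(w_Iw_0)$. Let $Z_I$ be the variety of representatives $g$ of $w_Iw_0$ such that $\phi(u)=\phi(g^{-1}ug)$ for $u\in U\cap gUg^{-1}$. It is a coset of the center of $L_I$. The function $\cJ_\pi$ transforms by $\psi\circ\phi$ on both sides, and it vanishes outside the sets $U(\F)Z_I(\F)U(\F)$ with $I$ stable under Frobenius \cite[\S14]{Steinberg}. The problem is therefore to understand $\cJ_\pi$ on each $Z_I(\F)$.

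\subsection{Known values of Bessel functions}

\subsubsection{General linear groups}
For $\GL_n$, the elements of $Z_I$ are anti-diagonal block matrices with scalar blocks \cite{Gelfand}. For blocks of sizes $(1,n-1)$, Curtis--Shinoda \cite{CS} showed that the values are exotic Kloosterman sums. For two blocks of any sizes, Zelingher \cite{Zel} expressed them as traces on exterior powers of Kloosterman sheaves, which gives the Weil bound in that case. Carmon--Zelingher \cite{CZ} and Zelingher \cite{Zel2} found that the analogous two-block values for Speh representations are matrix Kloosterman sums. For more blocks there are formulas in small rank and a recursion in terms of gamma factors \cite{Zel}.

\subsubsection{Other groups}
Cass--Gu--Zelingher \cite{CGZ} wrote the Bessel function of a generic principal series representation as a sum over a geometric crystal of Berenstein--Kazhdan \cite{BK}. For minuscule parabolic subgroups, they identified this sum with the trace function of a Kloosterman sheaf of Heinloth--Ng\^o--Yun \cite{HNY}, following Lam--Templier \cite{LT}. They leave open the non-minuscule parabolic subgroups and the generic representations outside the principal series. The open cell is not minuscule once the semisimple rank exceeds one, and $G_2$, $F_4$ and $E_8$ have no minuscule parabolic subgroups.

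\subsection{Main results}

\subsubsection{Bessel sheaves}
Every generic $\pi$ is the unique generic constituent of a Deligne--Lusztig character $R_S^\theta$. We fix such a pair $(S,\theta)$. Composing $\theta$ with the norm and $\psi$ with the trace gives a generic representation $\pi_m$ of $G(\F_m)$, the \emph{base change} of $\pi$. We also fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\mathbb{C}$.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible generic representation of $G(\F)$ and let $I\subset\Delta$ be stable under Frobenius. There exists a lisse Weil sheaf $\cB_{\pi,I}$ on $Z_I$, of rank $[W:W_I]$ and pure of weight zero, such that for all $m\ge1$ and $g\in Z_I(\F_m)$,
$$\cJ_{\pi_m}(g)=(-1)^{d_I}q^{-md_I/2}\tr\left(\Fr_{\F_m,g}\mid\cB_{\pi,I}\right).$$
If the center of $G$ is connected, then $\cB_{\pi,\emptyset}$ is geometrically irreducible.
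\end{theorem}

Geometrically, $\cB_{\pi,I}$ is the middle cohomology of the geometric crystal, also when $\pi$ is cuspidal.

\subsubsection{The Weil bound}

\begin{theorem}\label{thm:weil}
For every irreducible generic $\pi$ and every $g\in Z_I(\F)$,
$$|\cJ_\pi(g)|\le[W:W_I]\,q^{-d_I/2}.$$
More precisely,
$$\exp\Big((-1)^{d_I+1}\sum_{m\ge1}q^{md_I/2}\cJ_{\pi_m}(g)\frac{X^m}{m}\Big)$$
is a polynomial of degree $[W:W_I]$ whose roots lie on the unit circle. The bound is optimal for every $\pi$ and $g$, in the sense that $\limsup_m q^{md_I/2}|\cJ_{\pi_m}(g)|=[W:W_I]$.
\end{theorem}

For $\GL_n$ and blocks of sizes $n_1,\dots,n_s$, the bound reads
$$|\cJ_\pi(g)|\le\frac{n!}{n_1!\cdots n_s!}\,q^{-\frac12\sum_{i<j}n_in_j}.$$
For comparison, Schur orthogonality loses a factor of about $q^{r/2}$, where $r$ is the semisimple rank.

\subsubsection{A Sato--Tate law}
If $G=\GL_n$, some base change of $\pi$ lies in a principal series $\chi_1\circ\dots\circ\chi_n$. We say that $\pi$ is \emph{in general position} if the $n(n-1)$ characters $\chi_i\chi_j^{-1}$, $i\ne j$, are pairwise distinct. For $q\ge4$, this holds for the cuspidal representation attached to any faithful character of $\F_n^\times$.

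\begin{theorem}\label{thm:ST}
Let $n\ge2$ and $p>\max(n,5)$. Let $\pi$ be an irreducible generic representation of $\GL_n(\F)$ in general position. Then the geometric monodromy group of $\cB_{\pi,\emptyset}$ contains $\SL_{n!}$. As $m\to\infty$, the distribution of the numbers
$$q^{mn(n-1)/4}\,|\cJ_{\pi_m}(g)|,\qquad g\in Z_\emptyset(\F_m),$$
tends to the distribution of $|\tr A|$ for a Haar random matrix $A\in\mathrm{SU}(n!)$.
\end{theorem}

We do not determine the monodromy for other groups or other cells.

\subsubsection{The method}
We study the exponential sum on a toroidal compactification of $G$. At a boundary point, either a unipotent symmetry forces the relevant stalk to vanish, or the point is not a limit of the double coset that we sum over. This gives purity and lisseness. The same dichotomy lets us move the double coset to the boundary, where the Bessel sheaf breaks into Bessel sheaves of a Levi subgroup (Theorem~\ref{thm:constant}). This gives the rank and the monodromy.

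Several ideas come from earlier work. Playing two unipotent symmetries against each other is the method of Bezrukavnikov--Braverman--Mirkovi\'c \cite{BBM}. Nearby cycles were used as constant terms in \cite{ENV,BFO}. Braverman--Kazhdan \cite{BrK} used Lusztig's induction to reach non-split tori. In characteristic zero, the number $[W:W_I]$ appears in mirror symmetry for flag varieties \cite{Rietsch,LT,Chow}; we do not use those results.

\subsection*{Organization of the paper}
In Section~\ref{sec:crystals} we define the sheaves attached to geometric crystals. Section~\ref{sec:purity} shows that they are pure and lisse. Section~\ref{sec:constant} computes their constant terms and their rank. In Section~\ref{sec:applications} we relate them to generic representations and prove the three theorems above.

\section{Geometric crystals and their sheaves}\label{sec:crystals}

In this section, we introduce the sheaves to be studied and record a vanishing principle.

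\subsection{Notation}
Until Section~\ref{sec:applications} we work over an algebraic closure $k$ of $\F$. When weights or trace functions are mentioned, we descend to a finite field over which all the data are defined and split. Sheaves and complexes are constructible, with coefficients in $\overline{\mathbb{Q}}_\ell$. We write pullbacks as values: for instance, $\cF(xy)$ is the pullback of $\cF$ under multiplication. Given a function $a$ on a variety, $R\Psi$ denotes nearby cycles at $a=0$.

Let $B^-=TU^-$ be the opposite Borel subgroup and let $\dot w$ represent $w_0$. For a standard Levi subgroup $M$, we write $N\subset U$ and $N^-\subset U^-$ for the corresponding unipotent radicals. We write $U_M$, $U_M^-$ and $B_M^-$ for the intersections with $M$.

Let $\cS$ be the Artin--Schreier sheaf with trace function $\psi^{-1}$. Let $\cL$ be a Kummer sheaf on $T$, regarded also as a sheaf on $B^-$, and let $\cF$ be its extension by zero from $B^-$ to $G$. For $y\in W$ put $\cL_y(t)=\cL(yty^{-1})$. We call $\cL$ \emph{regular} if $\cL_y\not\cong\cL$ for $y\neq1$.

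\subsection{The sheaves}\label{sec:sheaves}
Fix non-degenerate homomorphisms $\phi\colon U\to\Ga$ and $\phi^-\colon U^-\to\Ga$. Fix $I\subset\Delta$ and put $d=d_I$. Let $R_I\subset L_I$ be the variety of representatives $n$ of $w_I$ with
$$\phi(u)=\phi^-(n^{-1}un)\qquad(u\in U\cap L_I).$$
It is a coset of the reduced center of $L_I$. Put
$$\cO=\{(n,x)\in R_I\times G\mid x\in UnU^-\}.$$
Orbits of unipotent groups on affine varieties are closed, and $UtnU^-=tUnU^-$ for $t\in T$. Hence $\cO$ is closed in $R_I\times G$. By the Bruhat decomposition, it is the product of $R_I$ and an affine space of dimension $\dim U+d$. The definition of $R_I$ ensures that
$$f(n,unv)=\phi(u)+\phi^-(v)\qquad(u\in U,\ v\in U^-)$$
is a well defined function on $\cO$. Let $\cW$ be the extension by zero of $\cS(f)$ to $R_I\times G$. We define
$$\cA(n,x)=\cW(n,x)\otimes\cF(x\dot w^{-1}),\qquad \cB=\cB^G_{I,\cL}=R^d\pr_!\cA.$$
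Here and below, $\pr$ is the projection to the parameter space.

The sheaf $\cA$ is a local system of rank one on the closed subvariety
$$X=\{(n,x)\in\cO\mid x\in B^-\dot w\},$$
which is the geometric crystal translated by $\dot w$. Left multiplication identifies $U\times X$ with an open subset of $\cO$. Thus $X\to R_I$ is smooth and affine, of relative dimension $d$.

We will also use the pullback of $\cA$ to $R_I\times U\times U^-$,
$$\cA^\natural(n,u,v)=\cS(\phi(u)+\phi^-(v))\otimes\cF(unv\dot w^{-1}).$$
The map $R_I\times U\times U^-\to\cO$ is a trivial fibration in affine spaces. Hence $R\pr_!\cA^\natural$ and $R\pr_!\cA$ agree up to an even shift and a Tate twist.

If $M\supset L_I$ is a standard Levi subgroup, the same construction for $M$ and the restrictions of $\phi$ and $\phi^-$ gives a sheaf $\cB^M_{I,\cL}$ on the same variety $R_I$. For $M=L_I$ the fibers of the crystal are points, so this sheaf has rank one.

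\subsection{A vanishing principle}
Let a smooth connected group $H$ act on a variety $Y$, and let $\cN$ be a local system of rank one on $H$. We say that a complex $\cK$ on $Y$ \emph{transforms by $\cN$} if $\cK(hy)\cong\cN(h)\otimes\cK(y)$ on $H\times Y$. By smooth base change, this property is preserved by $j_!$ and $Rj_*$ for an equivariant open immersion $j$, and by $R\Psi$ for an invariant function.

\begin{lemma}\label{lem:vanishing}
If $\cK$ transforms by a non-trivial $\cN$, then its stalks at fixed points of $H$ vanish, and $R\Gamma_c(Y,\cK)=0$.
\end{lemma}

\begin{proof}
Restrict the isomorphism to $H\times\{y\}$ for a fixed point $y$, or push it forward to $H$. In both cases we get a constant complex $C$ on $H$ with $C\cong\cN\otimes C$. This forces $C=0$.
\end{proof}

\section{Purity}\label{sec:purity}

In this section, we show that the boundary of a compactification of $G$ contributes nothing to the cohomology of $\cA$. We deduce that $\cB$ is pure and lisse.

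\subsection{Good and bad boundary points}
Choose a smooth fan whose support is the cone of dominant cocharacters, and let $\Tbar\supset T$ be its toric variety. Positive roots extend to regular functions on $\Tbar$, and dominant cocharacters extend to maps $\Aff^1\to\Tbar$. By \cite[\S6.2]{BrionKumar}, in any characteristic there is a smooth complete $G\times G$-variety $\Gbar\supset G$ containing $\Tbar$, such that
$$U\times\Tbar\times U^-\to\Gbar,\qquad(u,t,v)\mapsto utv$$
is an open immersion whose image meets every orbit. It follows that
\begin{equation}\label{eq:cover}
G\times\Tbar\times G\to\Gbar,\qquad(h_1,t,h_2)\mapsto h_1th_2
\end{equation}
is smooth and surjective. The preimage of $G$ is $G\times T\times G$.

Given $t\in\Tbar(k)$, let $M$ be the standard Levi subgroup with simple roots $\{\alpha\in\Delta\mid\alpha(t)\neq0\}$. Call a triple $(h_1,t,h_2)$ \emph{good} if $h_1,h_2\in NMN^-$. Call a point of $\Gbar(k)$ \emph{good} if it is the image of some good triple, and \emph{bad} otherwise.

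\subsubsection{Arcs with a good limit}
Let $\fo=k[[\varpi]]$ and $K=k((\varpi))$.

\begin{lemma}\label{lem:arcs}
Let $\mu$ be a dominant cocharacter with centralizer $M$. Suppose that an element $x\in U(K)\mu(\varpi)M(\fo)U^-(K)$ has a good limit in $\Gbar$. Then
$$x\in N(\fo)\mu(\varpi)M(\fo)N^-(\fo).$$
In particular, if $\mu=0$ then the limit lies in $G$.
\end{lemma}

\begin{proof}
Since \eqref{eq:cover} is smooth, we can lift $x$ to an $\fo$-point $(h_1,t,h_2)$ whose reduction is a good triple. Then $t\in\mu'(\varpi)T(\fo)$ for a dominant cocharacter $\mu'$. Let $M'$ be the centralizer of $\mu'$, with unipotent radicals $N'$ and $N'^-$. This is the Levi subgroup attached to the reduction of $t$.

By goodness, $h_1=u_1m_1v_1$ with factors in $N'(\fo)$, $M'(\fo)$ and $N'^-(\fo)$. We have $t^{-1}v_1t\equiv1$ modulo $\varpi$, so there is a factorization $(t^{-1}v_1t)h_2=u_2m_2v_2$ of the same kind. As $tu_2t^{-1}$ is integral,
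$$x=u_1m_1tu_2m_2v_2\in N'(\fo)\mu'(\varpi)M'(\fo)N'^-(\fo).$$
It remains to show that $\mu'=\mu$.

For a dominant character $\lambda$, let $\delta_\lambda$ be the regular function on $G$ with $\delta_\lambda(utv)=\lambda(t)^{-1}$ on $UTU^-$. It is a matrix coefficient of a lowest weight vector. The hypothesis on $x$ gives $\delta_\lambda(x)=\varpi^{-\langle\lambda,\mu\rangle}\delta_\lambda(m)$ for some $m\in M(\fo)$. Hence
$$\operatorname{val}\delta_\lambda(x)\ge-\langle\lambda,\mu\rangle,$$
with equality if $\lambda$ extends to a character of $M$. The same holds for $\mu'$ and $M'$.

Identify rational characters and cocharacters by a $W$-invariant inner product. Taking for $\lambda$ a positive multiple of $\mu$ gives $(\mu,\mu)\le(\mu,\mu')$. Taking a positive multiple of $\mu'$ gives $(\mu',\mu')\le(\mu,\mu')$. The sum of these inequalities is $(\mu-\mu',\mu-\mu')\le0$.
\end{proof}

\subsubsection{Vanishing at bad points}
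For a morphism of varieties $S\to R_I$, let $\cA_S$ and $\cW_S$ be the pullbacks to $S\times G$. We write $j$ for the open immersions induced by $G\subset\Gbar$.

\begin{lemma}\label{lem:bad}
Let $\bar x\in\Gbar(k)$ be bad.
\begin{enumerate}
\item The complex $Rj_*\cA_S$ vanishes on $S\times\{\bar x\}$.
\item Suppose that $S$ is the locus $a\neq0$ of a function $a$ on a variety $\Sbar$. Then $R\Psi(j_!\cA_S)$ vanishes on $a^{-1}(0)\times\{\bar x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both operations commute with smooth pullback, and the maps and actions below do not involve the coordinate $s\in S$. We may therefore prove the two statements together.

We first allow the two factors of $\cA_S$ to move independently. On $S\times G^3$, consider
$$\cA'(s,g_1,x,g_2)=\cW_S(s,x)\otimes\cF(g_1xg_2\dot w^{-1}),$$
and compactify the variable $x$. On the open set where $g_1=bu\in B^-U$ and $g_2=vb'\in U^-B$, the sheaf $\cA'$ is the tensor product of $\cA_S(s,uxv)$ with a local system of rank one in the variables $(g_1,g_2)$. The map $(g_1,x,g_2)\mapsto uxv$ extends to a smooth map for $x\in\Gbar$. Hence it suffices to prove the vanishing for $\cA'$ at the points with $x=\bar x$.

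Next, pull back along \eqref{eq:cover}, and use $y_1=g_1h_1$ and $y_2=h_2g_2$ as coordinates in place of $g_1$ and $g_2$. The sheaf becomes
\begin{equation}\label{eq:separated}
\cW_S(s,h_1th_2)\otimes\cF(y_1ty_2\dot w^{-1}),
\end{equation}
and the variable $t\in T$ is now allowed to tend to $\Tbar$. The group $U\times U^-$ acts by
$$(u,v)\cdot(h_1,t,h_2)=\left(uh_1v^{-1},\,t,\,(t^{-1}vt)h_2\right),$$
leaving $s$, $y_1$ and $y_2$ fixed. This action extends to $t\in\Tbar$, because conjugation by $t^{-1}$ multiplies the coordinate of a negative root $-\beta$ by $\beta(t)$. The sheaf \eqref{eq:separated} transforms by $\cS(\phi(u))$.

Fix a triple $(h_1,t,h_2)$ above $\bar x$, with Levi subgroup $M$. For this $t$, the extended map $v\mapsto t^{-1}vt$ is trivial on $N^-$. Suppose that $h_1\notin NMN^-$. Then $h_1\in u_0\dot yMN^-$ with $u_0\in U$ and $y$ outside the Weyl group of $M$. Some simple root $\alpha$ is such that $y^{-1}\alpha$ is a root of $N^-$, since otherwise $\dot y^{-1}B\dot y\subset MN$. Let $x_\alpha$ parametrize its root subgroup, and put
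$$u(c)=u_0x_\alpha(c)u_0^{-1},\qquad v(c)=h_1^{-1}u(c)h_1\in N^-.$$
The subgroup $c\mapsto(u(c),v(c))$ fixes our triple, and $\phi(u(c))$ is a non-zero multiple of $c$. Lemma~\ref{lem:vanishing} gives the vanishing.

If instead $h_2\notin NMN^-$, we argue in the same way with the action
$$(u,v)\cdot(h_1,t,h_2)=\left(h_1(tu^{-1}t^{-1}),\,t,\,uh_2v^{-1}\right)$$
and the homomorphism $\phi^-$.
\end{proof}

\subsection{Cohomology of the fibers}

\begin{theorem}\label{thm:pure}
We have $R^i\pr_!\cA=0$ for $i\ne d$, and $\cB$ is pointwise pure of weight $d$.
\end{theorem}

\begin{proof}
Take $S$ to be a point $n\in R_I(k)$. By Lemma~\ref{lem:arcs} with $\mu=0$, no good point of $\Gbar\setminus G$ lies in the closure of $UnU^-$. Together with Lemma~\ref{lem:bad}, this shows that $j_!\cA_S=Rj_*\cA_S$. As $\Gbar$ is complete,
$$H^i_c(X_n,\cA)\cong H^i(X_n,\cA)\qquad\text{for all }i.$$
The fiber $X_n$ is smooth and affine of dimension $d$. By Artin's vanishing theorem and duality, the left side vanishes for $i<d$ and the right side vanishes for $i>d$. For $i=d$, the left side has weights at most $d$ and the right side has weights at least $d$, by \cite[\S3.3]{Deligne}.
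\end{proof}

\subsection{Families}\label{sec:families}
Let $\nu$ be a dominant cocharacter of the center of $L_I$, with centralizer $M\supset L_I$. Let $\Sbar$ be a variety with morphisms $a\colon\Sbar\to\Aff^1$ and $n\colon\Sbar\to R_I$. Assume that $S=\{a\ne0\}$ is dense. We map $S$ to $R_I$ by $s\mapsto\nu(a(s))n(s)$, and we let $\cA^\natural_S$ be the pullback of $\cA^\natural$ to $S\times U\times U^-$.

\begin{proposition}\label{prop:commute}
The natural map $R\pr_!R\Psi\cA^\natural_S\to R\Psi R\pr_!\cA^\natural_S$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $Y^\circ$ be the variety of tuples $(s,u,m,v)$ with $s\in\Sbar$, $u\in N$, $m\in U_Mn(s)U_M^-$ and $v\in N^-$. Consider the morphism
$$Y^\circ\to\Sbar\times\Gbar,\qquad(s,u,m,v)\mapsto(s,\,u\,\nu(a(s))\,mv).$$
Over $S$, it is an isomorphism onto the support of $\cW_S$, so we may regard $\cA_S$ as a sheaf on $Y^\circ|_S$. The map $\Sbar\times U\times U^-\to Y^\circ$ is a trivial fibration in affine spaces. It therefore suffices to prove the statement for $\cA_S$ on $Y^\circ$.

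Factor our morphism as a dense open immersion $Y^\circ\subset Y$ followed by a proper map $\rho\colon Y\to\Sbar\times\Gbar$. Use a subscript $0$ for fibers over $a=0$. We claim that a closed point of $Y_0$ lies in $Y_0^\circ$ if and only if its image in $\Gbar$ is good.

A point of $Y_0^\circ$ gives the good triple $(u,\nu(0),mv)$. Conversely, a point of $Y_0$ is the limit of a $K$-point $(s,u,m,v)$ of $Y^\circ|_S$. Let $e>0$ be the valuation of $a(s)$. If the limit in $\Gbar$ is good, then Lemma~\ref{lem:arcs} with $\mu=e\nu$ shows that $u$, $m$ and $v$ are integral. The limit then lies in $Y^\circ$, which proves the claim.

Let $\cK$ be the nearby cycles on $Y_0$ of the extension of $\cA_S$ by zero. Since $\rho$ is proper, $R\rho_*\cK=R\Psi(j_!\cA_S)$. By the claim and Lemma~\ref{lem:bad}, the restriction of $\cK$ to $Y_0\setminus Y_0^\circ$ has zero direct image under $\rho$. Hence
$$R\Psi R\pr_!\cA_S=R\pr_*\cK=R\pr_!\left(\cK|_{Y_0^\circ}\right).\qedhere$$
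\end{proof}

\begin{corollary}\label{cor:lisse}
The sheaf $\cB$ is lisse on $R_I$.
\end{corollary}

\begin{proof}
Take $\nu=0$. Let $\Sbar$ be a smooth curve mapping to $R_I$, and let $a$ be a local parameter at a point $s$. Since $\cA$ is a local system on the smooth $R_I$-scheme $X$, its nearby cycles are its restriction to the fiber over $s$. By Proposition~\ref{prop:commute}, the pullback of $\cB$ to $\Sbar$ is lisse at $s$.

Thus $\cB$ is lisse on every smooth curve. It therefore has locally constant rank, and it has no non-zero local section with nowhere dense support. If $\iota$ is the inclusion of a dense open set on which $\cB$ is lisse, then $\cB$ embeds in $\iota_*\iota^*\cB$. Comparing the ranks of the stalks shows that the two sheaves are equal and lisse.
\end{proof}

\section{Constant terms}\label{sec:constant}

In this section, we compute the limit of $\cB$ in a dominant direction and use it to find the rank. We keep $\nu$ and $M=L_J$ as in Section~\ref{sec:families}. Let $W^J$ be the set of shortest representatives of $W/W_J$.

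\subsection{Degeneration of the kernel}
Consider the sheaf $\cF(g_1\nu(a)g_2)$ on $\Gm\times G\times G$, and let $\cG$ be its complex of nearby cycles on $G\times G$. For $y\in W^J$, let $\Omega_y$ be the set of pairs
\begin{equation}\label{eq:orbit}
(b_1\dot yvm^{-1},\ mu\dot y^{-1}b_2)\qquad(b_1,b_2\in B^-,\ m\in M,\ u\in N,\ v\in N^-).
\end{equation}
These sets are distinct orbits of the group $H=B^-\times B^-\times((N\times N^-)\rtimes M)$. The stabilizer of $(\dot y,\dot y^{-1})$ is connected: it is given by requiring $m$, $u$ and $v$ to lie in $\dot y^{-1}B^-\dot y$. There is a unique local system $\cG_y$ on $\Omega_y$ whose pullback under \eqref{eq:orbit} is $\cL(b_1)\otimes\cL(b_2)$. We extend it by zero.

\begin{lemma}\label{lem:kernel}
Suppose that $\cL$ is regular. Then $\cG$ is a sheaf that vanishes outside the orbits $\Omega_y$. Its restriction to $\Omega_y$ is $\cG_y$, and inertia acts there by the character $\nu^*\cL_y$.
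\end{lemma}

\begin{proof}
The product $g_1\nu(a)g_2$ is preserved by the following actions of $m\in M$, $v\in N^-$ and $u\in N$ on pairs $(g_1,g_2)$:
$$(g_1m^{-1},mg_2),\qquad(g_1v^{-1},\nu(a)^{-1}v\nu(a)g_2),\qquad(g_1\nu(a)u^{-1}\nu(a)^{-1},ug_2).$$
All three extend to $a=0$, where the conjugated elements become trivial. Hence $\cG$ transforms under $H$ by $\cL(b_1)\otimes\cL(b_2)$.

By the Bruhat decompositions of $G$ and $M$, every $H$-orbit contains a point $(\dot y_1,\dot y_2^{-1})$ with $y_1,y_2\in W$. Its stabilizer contains a copy of $T$ under which $\cG$ transforms by $\cL_{y_1}\otimes\cL_{y_2}^{-1}$. By Lemma~\ref{lem:vanishing} and regularity, the stalk vanishes unless $y_1=y_2$. In that case the orbit is one of the $\Omega_y$.

It remains to compute the stalk at $(\dot y,\dot y^{-1})$. The pairs $(\dot yu_1^{-1},u_2\dot y^{-1})$ with $u_1,u_2\in\dot y^{-1}U\dot y$ form a slice to the action of $B^-\times B^-$. On this slice our sheaf is $\cL_y(\nu(a))$, supported on the locus $u_1=\nu(a)u_2\nu(a)^{-1}$. In root coordinates $z_\beta$, the closure of this locus is given by
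$$z_\beta(u_1)=a^{\langle\beta,\nu\rangle}z_\beta(u_2)\ \text{ if }\langle\beta,\nu\rangle\ge0,\qquad z_\beta(u_2)=a^{-\langle\beta,\nu\rangle}z_\beta(u_1)\ \text{ if }\langle\beta,\nu\rangle<0.$$
It is smooth over $\Aff^1$. So the stalk is a line in degree zero, on which inertia acts by $\nu^*\cL_y$.
\end{proof}

\subsection{Gauss sums}
In the next two proofs we compute trace functions. We enlarge $\F$ so that all the data are defined and split over it. Sums run over points with values in $\F_r$, and $\chi$ and $\chi_y$ are the trace functions of $\cL$ and $\cL_y$. We write $\psi(u)$ and $\psi^-(v)$ for the characters of $U(\F_r)$ and $U^-(\F_r)$ given by $\phi$ and $\phi^-$.

For $y\in W$, let $A_y$ be the function supported on $B^-\dot yU^-$ with $A_y(b\dot yv)=\chi(b)$.

\begin{lemma}\label{lem:gauss}
There is a number $\beta\neq0$ such that for every $r$,
$$\sum_{u\in U}\psi(u)^{-1}A_y(u)=(-1)^{\ell(y)}\beta^r.$$
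\end{lemma}

\begin{proof}
The representation $\operatorname{Ind}_{B^-}^G\chi$ has a unique Whittaker vector $e_\chi$ with $e_\chi(1)=1$, and it is supported on $B^-U$. The standard intertwining operator from $\operatorname{Ind}_{B^-}^G\chi_y$ to $\operatorname{Ind}_{B^-}^G\chi$ is
$$(T_ye)(g)=\sum_{x\in B^-\backslash G}A_y(x^{-1})e(xg).$$
It sends $e_{\chi_y}$ to a multiple of $e_\chi$, and evaluation at $1$ shows that the scalar is our sum. For suitable representatives, $T_y$ is the product of the operators attached to the letters of a reduced word for $y$. So we may assume that $y$ is a simple reflection. The sum then runs over the non-trivial elements of one root subgroup. It is a Gauss sum times a value of $\chi$ at a fixed element of $T(\F)$, and the Hasse--Davenport relation applies.
\end{proof}

\subsection{Restriction to a Levi subgroup}
Let $S_0$ be either $R_I$ or a point of $R_I$. On $\Gm\times S_0$, put $\cB^\nu(a,n)=\cB^G_{I,\cL}(\nu(a)n)$.

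\begin{proposition}\label{prop:limit}
Suppose that $\cL$ is regular. In the Grothendieck group of sheaves on $S_0$,
$$[R\Psi\cB^\nu]=\sum_{y\in W^J}\left[\cB^M_{I,\cL_y}|_{S_0}\right],$$
where inertia acts on the term $y$ by $\nu^*\cL_y$. If all the $\nu^*\cL_y$ are trivial, then inertia acts trivially on the cohomology sheaves of $R\Psi\cB^\nu$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:commute} with $\Sbar=\Aff^1\times S_0$. The map
$$S_0\times B^-\times U\times U^-\times B^-\to G\times G,\qquad(n,b_1,u,v,b_2)\mapsto(b_1u,nv\dot w^{-1}b_2)$$
is smooth. Therefore
$$R\Psi\cA^\natural_S\cong\cS(\phi(u)+\phi^-(v))\otimes\cG(u,nv\dot w^{-1}).$$
Lemma~\ref{lem:kernel} now gives the assertions about inertia. With Theorem~\ref{thm:pure}, it also gives $(-1)^d[R\Psi\cB^\nu]=\sum_y[\cD_y]$, where
$$\cD_y=R\pr_!\left(\cS(\phi(u)+\phi^-(v))\otimes\cG_y(u,nv\dot w^{-1})\right).$$

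We compute the trace function of $\cD_y$. As $y\in W^J$, we have $M\cap\dot y^{-1}B^-\dot y=B_M^-$. Let $A'_y$ be the function supported on $N\dot y^{-1}B^-$ with $A'_y(u\dot y^{-1}b)=\chi(b)$. The trace function of $\cG_y$ is
$$(g_1,g_2)\mapsto\sum_{m\in M/B_M^-}A_y(g_1m)A'_y(m^{-1}g_2).$$
Hence that of $\cD_y$ is $n\mapsto\sum_{m\in M/B_M^-}\xi(m)\xi'(m^{-1}n)$, where
$$\xi(m)=\sum_{u\in U}\psi(u)^{-1}A_y(um),\qquad\xi'(m)=\sum_{v\in U^-}\psi^-(v)^{-1}A'_y(mv\dot w^{-1}).$$
For $u\in U_M$, $v\in U_M^-$ and $b\in B_M^-$, these functions satisfy
$$\xi(umb)=\psi(u)\xi(m)\chi_y(b),\qquad\xi'(bmv)=\chi_y(b)\xi'(m)\psi^-(v).$$
They are Whittaker vectors in principal series of $M$. So they are supported on the open cells $U_MB_M^-$ and $B_M^-\dot w_JU_M^-$, respectively. It follows that the trace function of $\cD_y$ is
\begin{equation}\label{eq:levi}
n\mapsto\xi(1)\,\xi'(\dot w_J)\sum_{\substack{u\in U_M,\ v\in U_M^-\\ unv\dot w_J^{-1}\in B_M^-}}\psi(u)^{-1}\psi^-(v)^{-1}\chi_y(unv\dot w_J^{-1}).
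\end{equation}

The sum in \eqref{eq:levi} is the trace function of the complex $R\pr_!\cA^\natural$ for $M$ and $\cL_y$. By Theorem~\ref{thm:pure}, the class of that complex over $k$ is $(-1)^{d-\dim N}[\cB^M_{I,\cL_y}]$.

The constant $\xi(1)$ is the sum in Lemma~\ref{lem:gauss}. The function $g\mapsto A_y'(\dot w_Jg\dot w^{-1})$ is the analog of $A_{y'}$ for the Borel subgroup $B$, where $y'=w_Jy^{-1}w_0$ has length $\dim N-\ell(y)$. So Lemma~\ref{lem:gauss}, with the roles of $B$ and $B^-$ exchanged, applies to $\xi'(\dot w_J)$. We conclude that
$$\xi(1)\xi'(\dot w_J)=(-1)^{\dim N}\beta_y^r,$$
where $\beta_y\ne0$ does not depend on $r$.

The trace functions over all the fields $\F_r$ determine the class of a complex \cite[Th\'eor\`eme 1.1.2]{Laumon}. Over $k$, we obtain $[\cD_y]=(-1)^d[\cB^M_{I,\cL_y}|_{S_0}]$.
\end{proof}

\subsection{The rank}

\begin{theorem}\label{thm:rank}
For every Kummer sheaf $\cL$, the sheaf $\cB^G_{I,\cL}$ has rank $[W:W_I]$.
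\end{theorem}

\begin{proof}
Suppose first that $\cL$ is regular. Fix $n\in R_I(k)$, and apply Proposition~\ref{prop:limit} with $S_0=\{n\}$ and $M=L_I$. Each term on the right has rank one. Since $\cB^\nu$ is lisse on $\Gm$, the stalk $\cB_n$ has dimension $[W:W_I]$.

In general, the rank at $n$ is $(-1)^d$ times the Euler characteristic of $R\Gamma_c(X_n,\cA)$. This Euler characteristic is determined by the exponential sums over all finite extensions, so it does not depend on $\ell$. By reduction modulo $\ell$, it does not change when $\cL$ is twisted by a Kummer sheaf of $\ell$-power order. Letting $\ell$ vary, we see that it does not depend on $\cL$. Regular Kummer sheaves exist, so the result follows.
\end{proof}

\begin{theorem}\label{thm:constant}
Suppose that $\cL$ is regular.
\begin{enumerate}
\item For $n\in R_I(k)$, the eigencharacters of inertia at $a=0$ on $\cB^G_{I,\cL}(\nu(a)n)$ are the $\nu^*\cL_y$ for $y\in W^J$, each repeated $[W_J:W_I]$ times.
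\item If $\nu$ is divisible by the order of $\cL$, then $\cB^\nu$ extends to a lisse sheaf on $\Aff^1\times R_I$. The restriction of this extension to $a=0$ is
$$\bigoplus_{y\in W^J}\cB^M_{I,\cL_y}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
The first part follows from Proposition~\ref{prop:limit} and Theorem~\ref{thm:rank}.

For the second part, consider the inertia group at a generic point of the divisor $a=0$, acting on the generic stalk $V$ of $\cB^\nu$. It surjects onto the inertia group of $\Aff^1$ at $0$, with a pro-$p$ kernel $P$. The generic stalk of $R\Psi\cB^\nu$ is $V^P$. By Proposition~\ref{prop:limit} and Theorem~\ref{thm:rank}, we have $\dim V^P=[W:W_I]=\dim V$, and the quotient group acts trivially. Thus $\cB^\nu$ is unramified along the divisor. It extends by purity of the branch locus.

The restriction of the extension to $a=0$ is $R\Psi\cB^\nu$. It is pure, hence geometrically semisimple \cite[1.8.10, 3.4.1]{Deligne}. Its class determines it, and Proposition~\ref{prop:limit} gives the formula.
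\end{proof}

\section{Applications}\label{sec:applications}

In this section, we return to a group $G$ over $\F$ and prove the theorems of the introduction.

\subsection{Deligne--Lusztig characters}
Let $S\subset G$ be a maximal torus over $\F$ and let $\theta$ be a character of $S(\F)$. We need two known facts about $R_S^\theta$.

The first is that $R_S^\theta$ has exactly one generic irreducible constituent, and that every generic irreducible representation arises in this way \cite{Curtis}. The multiplicity of this constituent is $\varepsilon=(-1)^{\ell(w)}$, where $w\in W$ is the type of $S$. The corresponding sign over $\F_m$ is $\varepsilon^m$.

To state the second, conjugate $S$ to $T$ over $k$, and let $\cL$ be the Kummer sheaf on $T$ obtained from $\theta$. Let $\widetilde G$ be the variety of pairs $(x,B')$, where $B'$ is a Borel subgroup containing $x$. Conjugating $B'$ to $B^-$ defines a map $\widetilde G\to T$. Let $\cK$ be the derived direct image on $G$ of the pullback of $\cL$ to $\widetilde G$.

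Up to a shift, $\cK$ is the intermediate extension of its restriction to the regular semisimple locus. There it is the direct image of the Kummer sheaf of $\theta$ from the covering $\{(x,hS)\mid h^{-1}xh\in S\}$, which is defined over $\F$. This gives $\cK$ a Weil structure. \emph{Its trace function is $R_S^\theta$, for every $p$ and $q$.} This follows from the character formulas \cite[Theorem 4.2]{DL} and \cite[Theorem 8.5]{LusztigCS}, together with the equality of the two kinds of Green functions \cite{LusztigGreen}, \cite[Theorem 5.5]{Shoji}. The same statement applies over each $\F_m$.

\subsection{Bessel sheaves and the Weil bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\dot w\in G(\F)$ and put $\phi^-(v)=\phi(\dot wv\dot w^{-1})$. Then $g\mapsto g\dot w$ identifies $Z_I$ with $R_I$. Write $d=d_I$ and $e=\dim U$. Consider the Weil complex on $Z_I$
$$\cE=R\pr_!\left(\cW(g\dot w,x\dot w)\otimes\cK(x)\right),$$
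where $(g,x)\in Z_I\times G$. For $g\in Z_I(\F)$, the rational points of $UgU$ form the double coset $U(\F)gU(\F)$, which has $q^{e+d}$ elements. The trace of Frobenius on $\cE_g$ is thus $q^{e+d}$ times the average of
$$\psi(-\phi(u_1)-\phi(u_2))\,R_S^\theta(u_1gu_2)$$
over $u_1,u_2\in U(\F)$. The constituents that are not generic contribute zero to this average. Arguing in the same way over $\F_m$, we get
\begin{equation}\label{eq:trace}
\tr(\Fr_{\F_m,g}\mid\cE)=\varepsilon^mq^{m(e+d)}\cJ_{\pi_m}(g)\qquad(g\in Z_I(\F_m)).
\end{equation}

Now pass to a finite extension over which $G$ is split and $S$ is conjugate to $T$. Over it, the Weil structure on $\cK$ is the one coming from $\widetilde G$. We compute $\cE$ on the variety of triples $(g,x,B')$ with $x\in UgU\cap B'$, by integrating first over $x$.

Suppose that $B'$ is not opposite to $B$. Then the unipotent radical of $B'$ contains a $U$-conjugate of a simple root subgroup. This subgroup acts on $UgU\cap B'$ by left translation, and the coefficient sheaf transforms by a non-trivial Artin--Schreier sheaf. By Lemma~\ref{lem:vanishing}, such $B'$ contribute nothing.

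The Borel subgroups opposite to $B$ are the groups $uB^-u^{-1}$ with $u\in U$, and conjugation by $u$ preserves the coefficient sheaf. Hence
$$\cE\cong R\pr_!\cA\,[-2e](-e).$$
By Theorem~\ref{thm:pure}, Corollary~\ref{cor:lisse} and Theorem~\ref{thm:rank}, the complex $\cE$ is a lisse sheaf of rank $[W:W_I]$ placed in degree $2e+d$, and this sheaf is pure of weight $2e+d$. These properties then hold over $\F$ as well.

Let $\cB_{\pi,I}$ be $\mathcal{H}^{2e+d}(\cE)(e+d/2)$, with the action of Frobenius multiplied by $\varepsilon$. The required formula is \eqref{eq:trace}.

Finally, suppose that the center of $G$ is connected and that $I=\emptyset$, so that $d=e$. Schur orthogonality gives $\sum_{x\in G(\F_m)}|\cJ_{\pi_m}(x)|^2=|G(\F_m)|/\dim\pi_m$. The formula for the degree of a generic character \cite[\S10]{DL} gives $\dim\pi_m=(1+o(1))q^{me}$. Keeping only the open cell, we find that
$$\limsup_{m\to\infty}\ q^{-m\dim T}\sum_{g\in Z_\emptyset(\F_m)}\left|\tr(\Fr_{\F_m,g}\mid\cB_{\pi,\emptyset})\right|^2\le1.$$
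A lisse pure sheaf is geometrically semisimple. By the trace formula and \cite{Deligne}, the left side is the dimension of the algebra of geometric endomorphisms of $\cB_{\pi,\emptyset}$. So this sheaf is geometrically irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weil}]
By Theorem~\ref{thm:main}, the series is $\det(1-X\Fr_{\F,g}\mid\cB_{\pi,I})$. Frobenius has $[W:W_I]$ eigenvalues, all of absolute value one, which gives the bound. Their $m$-th powers come simultaneously arbitrarily close to $1$ for infinitely many $m$, which gives optimality.
\end{proof}

\subsection{The Sato--Tate law}

\begin{proof}[Proof of Theorem~\ref{thm:ST}]
Over $k$, our sheaf is the sheaf $\cB=\cB^{\GL_n}_{\emptyset,\cL}$ on $R_\emptyset=T$, where $\cL$ corresponds to $(\chi_1,\dots,\chi_n)$. For $\GL_n$, every pair $(\phi,\phi^-)$ comes from a suitable choice of $\dot w$. So all sheaves of this form are irreducible, by Theorem~\ref{thm:main}. The characters $\chi_i$ are distinct, so $\cL$ is regular. Let $\Gamma\subset\GL(V)$ be the geometric monodromy group. Its identity component $\Gamma^0$ is semisimple \cite[1.3.9, 3.4.1]{Deligne}. We prove that $\Gamma^0=\SL(V)$ by induction on $n$.Let $n=2$. The fiber of the crystal over $\operatorname{diag}(t_1,t_2)$ is the curve $xy=-t_1/t_2$, and $f$ is a linear form in $x$ and $y$ with non-zero coefficients. Up to a translation and a twist of rank one, $\cB$ is the pullback of the Kloosterman sheaf on $\Gm$ with characters $\chi_1,\chi_2$. Wild inertia at infinity acts on that sheaf by two distinct characters of order $p$ \cite{KatzGKM}. Hence the image of $\Gamma$ in $\mathrm{PGL}_2$ contains an element of order $p\ge7$. This image is then either $\mathrm{PGL}_2$ or contained in the normalizer of a torus. In the second case, the Kloosterman sheaf is isomorphic to its twist by the quadratic Kummer sheaf. Its local monodromy at $0$ then shows that $\chi_1\chi_2^{-1}=\chi_2\chi_1^{-1}$, which is excluded.

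Let $n\ge3$. Apply Theorem~\ref{thm:constant}(2) with $M=\GL_{n-1}\times\GL_1$. We get a lisse sheaf on $\Aff^1\times T$ with monodromy group $\Gamma$, whose restriction to $\{0\}\times T$ is $V_1\oplus\dots\oplus V_n$. Here $V_i$ is the external product of $\chi_i$ with the sheaf for $\GL_{n-1}$ and the characters $(\chi_h)_{h\neq i}$. By induction, the monodromy group of $V_i$ contains $\SL(V_i)$.

By Theorem~\ref{thm:constant}(1), the eigencharacters of $\operatorname{End}(V_i)$ along the cocharacter $(1,0,\dots,0)$ are the $\chi_h\chi_l^{-1}$ with $h,l\ne i$. By general position, this set determines $i$. So for $i\ne j$, neither $V_i$ nor its dual is a twist of $V_j$ by a sheaf of rank one. The Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{KatzESDE} says that under exactly these conditions the factors are independent. Thus
\begin{equation}\label{eq:product}
\Gamma^0\supset\SL(V_1)\times\dots\times\SL(V_n).
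\end{equation}

In particular, $V$ is multiplicity free under $\Gamma^0$, and each constituent is a sum of some of the $V_i$. The permutation action of $\Gamma$ on the constituents defines a Galois covering of $\Aff^1\times T$. This covering is trivial over $\{0\}\times T$, and its degree is prime to $p$ because $p>n$. The affine line has no non-trivial Galois coverings of degree prime to $p$, so the covering is trivial. Since $\Gamma$ acts irreducibly on $V$, so does $\Gamma^0$.

By \eqref{eq:product}, the Lie algebra of $\Gamma^0$ contains $\operatorname{diag}(1,-1,0,\dots,0)$. A semisimple Lie subalgebra of $\mathfrak{gl}(V)$ that acts irreducibly and contains such an element is $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$, by a theorem of Kostant \cite[Theorem 1.2]{KatzESDE}. In the last two cases, $\cB$ is a twist of its dual by a sheaf of rank one. Theorem~\ref{thm:constant}(1) then gives an involution $\sigma$ of $\{1,\dots,n\}$ such that $\chi_i\chi_{\sigma(i)}$ does not depend on $i$. As $n\ge3$, there are $i$ and $j$ in different orbits of $\sigma$. The equality
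$$\chi_i\chi_j^{-1}=\chi_{\sigma(j)}\chi_{\sigma(i)}^{-1}$$
contradicts general position. Therefore $\Gamma^0=\SL(V)$.

The arithmetic and geometric monodromy groups of $\operatorname{End}(\cB_{\pi,\emptyset})$ are consequently both equal to $\mathrm{PGL}_{n!}$. By Deligne's equidistribution theorem \cite[Theorem 9.2.6]{KS}, the Frobenius classes become equidistributed in $\mathrm{PU}(n!)$ as $m\to\infty$. The function $A\mapsto|\tr A|$ factors through this group, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ} J.~L. Alperin and G.~D. James. Bessel functions on finite groups. \emph{J. Algebra}, 171:524--530, 1995.

\bibitem{BK} A.~Berenstein and D.~Kazhdan. Geometric and unipotent crystals II. In \emph{Quantum groups}, Contemp. Math. 433. Amer. Math. Soc., 2007.

\bibitem{BBM} R.~Bezrukavnikov, A.~Braverman, and I.~Mirkovi\'c. Some results about geometric Whittaker model. \emph{Adv. Math.}, 186:143--152, 2004.

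\bibitem{BFO} R.~Bezrukavnikov, M.~Finkelberg, and V.~Ostrik. Character $D$-modules via Drinfeld center of Harish-Chandra bimodules. \emph{Invent. Math.}, 188:589--620, 2012.

\bibitem{BrK} A.~Braverman and D.~Kazhdan. $\gamma$-sheaves on reductive groups. In \emph{Studies in memory of Issai Schur}, Progr. Math. 210. Birkh\"auser, 2003.

\bibitem{BrionKumar} M.~Brion and S.~Kumar. \emph{Frobenius splitting methods in geometry and representation theory}. Progr. Math. 231. Birkh\"auser, 2005.

\bibitem{CZ} O.~Carmon and E.~Zelingher. On Ginzburg--Kaplan gamma factors and Bessel--Speh functions for finite general linear groups. arXiv preprint, 2024.

\bibitem{CGZ} R.~Cass, M.~Gu, and E.~Zelingher. Kloosterman sheaves and Bessel functions for generic principal series of finite groups. arXiv:2608.24836, 2026.

\bibitem{Chow} C.~H. Chow. The $D_\hbar$-module mirror conjecture for flag varieties. arXiv preprint, 2023.

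\bibitem{Curtis} C.~W. Curtis. On the Gelfand--Graev representations of a reductive group over a finite field. \emph{J. Algebra}, 157:517--533, 1993.

\bibitem{CS} C.~W. Curtis and K.~Shinoda. Zeta functions and functional equations associated with the components of the Gelfand--Graev representations of a finite reductive group. \emph{Adv. Stud. Pure Math.}, 40:121--139, 2004.

\bibitem{Deligne} P.~Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem{DL} P.~Deligne and G.~Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.}, 103:103--161, 1976.

\bibitem{ENV} M.~Emerton, D.~Nadler, and K.~Vilonen. A geometric Jacquet functor. \emph{Duke Math. J.}, 125:267--278, 2004.

\bibitem{Gelfand} S.~I. Gel'fand. Representations of the full linear group over a finite field. \emph{Math. USSR Sb.}, 12:13--39, 1970.

\bibitem{HNY} J.~Heinloth, B.~C. Ng\^o, and Z.~Yun. Kloosterman sheaves for reductive groups. \emph{Ann. of Math.}, 177:241--310, 2013.

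\bibitem{KatzGKM} N.~M. Katz. \emph{Gauss sums, Kloosterman sums, and monodromy groups}. Ann. of Math. Stud. 116. Princeton Univ. Press, 1988.

\bibitem{KatzESDE} N.~M. Katz. \emph{Exponential sums and differential equations}. Ann. of Math. Stud. 124. Princeton Univ. Press, 1990.

\bibitem{KS} N.~M. Katz and P.~Sarnak. \emph{Random matrices, Frobenius eigenvalues, and monodromy}. Amer. Math. Soc. Colloq. Publ. 45, 1999.

\bibitem{LT} T.~Lam and N.~Templier. The mirror conjecture for minuscule flag varieties. \emph{Duke Math. J.}, 173:75--175, 2024.

\bibitem{Laumon} G.~Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES}, 65:131--210, 1987.

\bibitem{LusztigCS} G.~Lusztig. Character sheaves II. \emph{Adv. Math.}, 57:226--265, 1985.

\bibitem{LusztigGreen} G.~Lusztig. Green functions and character sheaves. \emph{Ann. of Math.}, 131:355--408, 1990.

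\bibitem{Nien} C.~Nien. A proof of the finite field analogue of Jacquet's conjecture. \emph{Amer. J. Math.}, 136:653--674, 2014.

\bibitem{Rietsch} K.~Rietsch. A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$. \emph{Adv. Math.}, 217:2401--2442, 2008.

\bibitem{Shoji} T.~Shoji. Character sheaves and almost characters of reductive groups II. \emph{Adv. Math.}, 111:314--354, 1995.

\bibitem{Steinberg} R.~Steinberg. \emph{Lectures on Chevalley groups}. Yale University, 1968.

\bibitem{Zel} E.~Zelingher. On values of the Bessel function for generic representations of finite general linear groups. \emph{Adv. Math.}, 434:109314, 2023.

\bibitem{Zel2} E.~Zelingher. On exotic matrix exponential sums and Bessel--Speh functions. arXiv:2507.06394, 2025.

\end{thebibliography}
\end{document}
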